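\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{exam}{Example}
\newcommand{\bc}{\mathbb C}\newcommand{\bq}{\mathbb Q}\newcommand{\bz}{\mathbb Z}
\newcommand{\bt}{\mathbb T}\newcommand{\bp}{\mathbb P}\newcommand{\ba}{\mathbb A}
\newcommand{\co}{\mathcal O}\newcommand{\ck}{\mathcal K}\newcommand{\cl}{\mathcal L}
\newcommand{\cy}{\mathcal Y}\newcommand{\cc}{\mathcal C}\newcommand{\cm}{\mathcal M}
\newcommand{\lam}{\lambda}\newcommand{\ul}{{\underline\lambda}}
\newcommand{\eps}{\varepsilon}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\val}{\operatorname{val}}\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Sk}{\mathrm{Sk}}\newcommand{\IC}{\mathrm{IC}}

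\begin{document}
\title{Polygons in the affine building, rational curves and the canonical bases of tensor invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the geometric Satake correspondence, the top components of a variety of $n$-gons in the affine building give a basis of the invariants in an $n$-fold tensor product. We show, for every $n$ and every simple group, that the products of these invariants are determined by counts of rational curves in a space of configurations of flags. It follows that they are the theta functions of Gross, Hacking, Keel and Kontsevich. As an application we prove the symmetry conjecture of Baumann, Gaussent and Littelmann for the Mirkovi\'c--Vilonen bases of tensor products.
\end{abstract}

\tableofcontents

\section{Introduction}

We determine the invariant vectors which the geometric Satake correspondence attaches to families of polygons in the affine building. They turn out to be theta functions, so they and their products can be computed by counting broken lines.

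The path model \cite{L} counts the invariants in a tensor product. Gaussent and Littelmann \cite{GL1,GL2} gave this count a geometric meaning: an LS-gallery indexes a cell whose closure is a Mirkovi\'c--Vilonen (MV) cycle, and hence it indexes a vector of a representation. With Baumann they extended these MV bases to all tensor products \cite{BGL}. The galleries label the vectors, but they do not tell us what the vectors are. The known formulas involve intersection multiplicities on singular varieties, and in general the vectors differ from those of the dual canonical basis \cite{FKK,BGL}.

Let $G$ be a simple adjoint group and let $G^\vee$ be its Langlands dual. For $n\ge3$ consider the algebra of invariants
$$
R=\bigoplus_{\lam_1,\dots,\lam_n}\bigl(V(\lam_1)\otimes\cdots\otimes V(\lam_n)\bigr)^{G^\vee},
$$
with the Cartan product in each factor. Every top component of the variety of $n$-gons with sides $\lam_1,\dots,\lam_n$ defines an element of $R$. These elements form the \emph{Satake basis} \cite{FKK}. Goncharov and Shen \cite{GS1} labelled it by a set $\Xi$ of tropical points of the variety $U$ of configurations of $n$ decorated flags for $G$. We write $b_l$ for the vector with label $l$.

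The simplest vectors of the basis are the products $b_\kappa$ of pairings between neighbouring factors, indexed by $n$-tuples $\kappa$ of dominant coweights. Let $\mathsf N(l_1,\dots,l_r)$ be the number of rational curves in $U$ which pass through a given generic point and go to infinity, at $r$ given generic places, in the directions $l_1,\dots,l_r$.

\medskip\noindent
{\bf Theorem \ref{thCount}.} {\it Let $l_1,\dots,l_r\in\Xi$ and let $\kappa$ be regular dominant. The coefficient of $b_\kappa$ in $b_{l_1}\cdots b_{l_r}$ is $\mathsf N(l_1,\dots,l_{r-1},l_r-\kappa)$.}
\medskip

The same numbers define the mirror algebra of $U$, by the work of Keel and Yu \cite{KY} and of Mandel \cite{Ma}. The localization $R^\times=R[b_\kappa^{-1}]$ is an upper cluster algebra \cite{GS2,SW}, so it has a theta basis \cite{GHKK}, and we obtain our main result.

\medskip\noindent
{\bf Theorem \ref{thTheta}.} {\it For every $G$ and every $n\ge 3$, the Satake basis of $R^\times$ is its theta basis.}
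\medskip

Thus the Satake basis contains all cluster monomials, it is positive in every cluster, and it is permuted by all cluster automorphisms. The case $n=3$ amounts to a statement about the functions on a maximal unipotent subgroup, which was suggested in \cite{BKK} and conjectured in \cite[Conjecture 6.9]{Ka}. Polygons with more sides govern the tensor products. The definition of their MV bases treats the two ends of a gallery, and the two opposite Borel subgroups, quite differently. Nevertheless Baumann, Gaussent and Littelmann conjectured a symmetry \cite[Section 5]{BGL}. It has been verified in type ${\tt A}_1$ \cite{BD} and for some families of weights in type ${\tt A}$ \cite{P}. We prove it in general.

\medskip\noindent
{\bf Theorem \ref{thSym}.} {\it The Chevalley involution, combined with the reversal of the factors, maps the MV basis of $V(\lam_1)\otimes\cdots\otimes V(\lam_n)$ onto the MV basis of $V(\lam_n^*)\otimes\cdots\otimes V(\lam_1^*)$.}
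\medskip

The idea of the proof of Theorem \ref{thCount} is the following. The coefficient is the multiplicity of a component in the limit of a family of polygons. We compute it on a transversal slice, chosen so that a twisted loop rotation contracts it. This turns the local multiplicity into a global count, and the points of the slice are rational curves in $U$. The volume form of $U$ then shows that each point lies on a single component and counts once.

Several ingredients come from earlier work. The description of products by degenerations goes back to Anderson \cite{An}; it was proved for MV cycles in \cite{BKK}, and we adapt it to polygons. Loops with algebraically independent leading coefficients are used in \cite{GS1}. Lemma \ref{leCurve}\,(a) is an elementary form of the theorem on skeletal curves in \cite{KY}.

Section \ref{sePrel} fixes the notation and collects the known results on cluster structures. Section \ref{seFusion} expresses the product by a degeneration. In Section \ref{seLocal} we prove a local rigidity property of loops, and in Section \ref{seGlobal} we pass to rational curves and prove Theorem \ref{thCount}. Theorems \ref{thTheta} and \ref{thSym} are proved in Sections \ref{seTheta} and \ref{seSym}.

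\section{Preliminaries}\label{sePrel}

The group $G$ is split over $\bq$. We fix a Borel subgroup $B=TN$, its opposite $B^-=TN^-$, and simple root subgroups $x_c:\bc\to N$. The coweight lattice $\Lambda$ is the weight lattice of $G^\vee$. We write $2\rho$ for the sum of the positive roots of $G$, and $\lam^*=-w_0\lam$. The standard lift $\bar w_0$ of $w_0$ satisfies $\bar w_0^2=1$, since $G$ is adjoint.

Let $\co=\bc[[t]]$ and $\ck=\bc(\!(t)\!)$. The affine Grassmannian $\Gr=G(\ck)/G(\co)$ has base point $o$. For $\lam$ dominant, $d(go,g'o)=\lam$ means $g^{-1}g'\in G(\co)t^\lam G(\co)$.

\subsection{Polygons and the Satake basis}

For a sequence $\ul=(\lam_1,\dots,\lam_n)$ of dominant coweights put $|\ul|=\la\rho,\sum\lam_i\ra$. Let $C(\ul)$ be the variety of chains $(y_0=o,y_1,\dots,y_n)$ with $d(y_{i-1},y_i)=\lam_i$. It is smooth of dimension $2|\ul|$. The \emph{polygons} are the chains with $y_n=o$. They form a subvariety $P(\ul)$ of dimension at most $|\ul|$, and a component of dimension $|\ul|$ is a \emph{top component}. Replacing the conditions by $d(y_{i-1},y_i)\le\lam_i$ gives projective varieties $\bar P(\ul)\subset\bar C(\ul)$.

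We normalize intersection complexes to be the constant sheaf in degree $0$ on the smooth locus. By \cite{MV}, the cohomology $H^*(\bar C(\ul),\IC)$ is even and equals $V(\ul)=V(\lam_1)\otimes\cdots\otimes V(\lam_n)$. Moreover (see \cite{FKK})
\begin{equation}\label{eqSat}
V(\ul)^{G^\vee}=H^{2|\ul|}_{\bar P(\ul)}\bigl(\bar C(\ul),\IC\bigr)\ \xrightarrow{\ \sim\ }\ H^{2|\ul|}_{P(\ul)}\bigl(C(\ul),\bc\bigr),
\end{equation}
where the arrow is restriction. The fundamental classes of the top components $Z$ form a basis of the last space. The corresponding invariants $b_Z$ form the Satake basis. The Cartan projections $V(\lam)\otimes V(\lam')\to V(\lam+\lam')$ are normalized by $1\otimes1\mapsto1$, where $1\in H^0$ is the lowest weight vector.

A polygon is \emph{pinned} if $y_1=t^{\lam_1}o$. The stabilizer of $t^{\lam_1}o$ in $G(\co)$ is connected, so the components of $P(\ul)$ correspond to the components of the variety of pinned polygons. We use the same letter for both.

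\subsection{Configurations of decorated flags}

A \emph{decorated flag} is a point of $G/N$. A pair $(A,A')$ is \emph{generic} if it equals $(gN,gh\bar w_0N)$ with $g\in G$ and $h\in T$. Both $g=g(A,A')$ and $h=h(A,A')$ are then unique. Let $U$ be the variety of $G$-orbits of tuples $(A_i)_{i\in\bz/n}$ in which all pairs $(A_{i-1},A_i)$ are generic. Put
$$
F_i=g(A_i,A_{i+1}),\qquad h_i=h(A_{i-1},A_i),\qquad\text{so that}\quad F_i=F_{i-1}h_i\bar w_0u_i\ \text{ with }u_i\in N.
$$
We call the $F_i$ the \emph{frames}, and normalize $F_0=1$. The functions $h_1,\dots,h_{n-1},u_1,\dots,u_{n-2}$ identify $U$ with a principal open subset of $T^{n-1}\times N^{n-2}$. So $U$ is smooth, affine and factorial. Let $m=\dim U$. The torus $T^n$ acts by $A_i\mapsto A_i\tau_i$, that is, by
\begin{equation}\label{eqAct}
h_i\mapsto\tau_{i-1}^{-1}h_i\,w_0(\tau_i),\qquad u_i\mapsto\tau_i^{-1}u_i\tau_i .
\end{equation}

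A \emph{loop} is a point of $U(\ck)$. Let $\cl(\ul)$ be the set of loops with $u_i\in N(\co)$ and $h_i\in t^{\lam_i}T(\co)$ for all $i$. Such a loop defines the pinned polygon $y_i=F_io$.

To go back from polygons to loops, call $A$ \emph{integral} at $y=go$ if $A\in gG(\co)N(\ck)$. Let $v$ be a highest weight vector of the self-dual $G$-module of highest weight $2\rho$, and put $D(gN,g'N)=\la gv,g'v\ra$. This invariant function is nonzero exactly on the generic pairs, where it is a constant multiple of $h^{-2\rho}$.

\begin{lemma}\label{leLift}
Let $d(y,y')=\lam$, and let $A,A'$ be integral at $y,y'$. Then $\val D(A,A')\ge-\la2\rho,\lam\ra$. In case of equality, $g=g(A,A')$ and $h=h(A,A')$ satisfy $h\in t^\lam T(\co)$, $y=go$ and $y'=gho$. The same holds over any extension field of $\bc$.
\end{lemma}

\begin{proof}
We may assume $y=o$, $y'=t^\lam o$, $A=kN$ and $A'=t^\lam k'N$ with $k,k'\in G(\co)$. The smallest weight of $\lam$ on the module is $-\la 2\rho,\lam\ra$, which gives the inequality.

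Suppose that equality holds. Then $k'v$ modulo $t$ has a nonzero component of that weight. So $k'\in Q(\co)\bar w_0N(\co)$, where $Q\supset B$ is the parabolic subgroup defined by $\lam$. The group $t^\lam Q(\co)t^{-\lam}$ fixes $y$ and $y'$, so we may assume $A'=t^\lam\bar w_0N$. Now equality means $k\in N^-(\co)T(\co)N(\co)$. Since $N^-(\co)$ fixes $y$, $y'$ and $A'$, we may assume $k\in T(\co)$, and then the claim is clear.
\end{proof}

\subsection{Cluster structures}\label{suCluster}

Let $(c_1,c_2,\dots)$ be a concatenation of $n-2$ reduced words for $w_0$, called the \emph{blocks}. Given $p_j\in\bc^*$, let $x^{(i)}$ be the product of the $x_{c_j}(p_j)$ over the first $i-1$ blocks. The configurations
\begin{equation}\label{eqTorus}
A_0=N,\qquad A_i=x^{(i)}\tau_i\bar w_0N\quad(1\le i\le n-1,\ \tau_i\in T)
\end{equation}
form an open torus $\bt\subset U$. An index $j$ is \emph{mutable} if the letter $c_j$ occurs again later. If $j^+$ is its next occurrence, put $Y_j=p_{j^+}/p_j$.

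\begin{fact}[\cite{SW,GS2}]\label{faX}
Up to codimension two, $U$ is a cluster Poisson variety with seed torus $\bt$ and mutable coordinates $Y_j$. This seed has a reddening sequence.
\end{fact}

In particular the invariant volume form $\Omega$ of $\bt$ extends to a nowhere vanishing form on $U$. It has logarithmic poles on every normal crossing compactification. Let $\Sk$ be the cocharacter lattice of $\bt$. Its nonzero elements, viewed as monomial valuations, are the multiples of the divisorial valuations along which $\Omega$ has a pole \cite{KY}.

Let $j$ be mutable and lie in the $i$-th block. Let $\omega$ be the fundamental coweight attached to $c_j$, and let $w$ be the product of the simple reflections of this block up to position $j$. Write $w\omega=\lam_+-\lam_-$ with $\lam_\pm$ dominant and of disjoint supports. Define a degree $\ul^{(j)}$ by
\begin{equation}\label{eqDeg}
\lam_i=\lam_+,\qquad\lam_{i+1}=\lam_-^*,\qquad\lam_n=\omega^*,
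\end{equation}
all other entries being $0$. Since $w\omega$ is an extremal weight of $V(\omega)$, the invariants of this degree are unique up to a scalar.

\begin{fact}[\cite{GS2,SW}]\label{faA}
Let $R^\times$ be obtained from $R$ by inverting the pairings in $V(\omega^*)\otimes V(\omega)$, for $\omega$ fundamental, between cyclically neighbouring factors. Then $R^\times$ is the upper cluster algebra of a seed whose frozen variables are these pairings and whose mutable variables are nonzero invariants of the degrees $\ul^{(j)}$.
\end{fact}

The \emph{theta basis} of $R^\times$ is the one attached to this seed in \cite{GHKK}.

\section{Fusion of polygons}\label{seFusion}

Let $Z_1,\dots,Z_r$ be top components with sides $\ul^1,\dots,\ul^r$, and put $\ul=\sum_a\ul^a$. Fix distinct points $z_1,\dots,z_r$ of the affine line with coordinate $z$. For $s\in\bc$ put $q_s=\prod_a(z-sz_a)$. The spaces $G(\bc[z,q_s^{-1}])/G(\bc[z])$ form the Beilinson--Drinfeld Grassmannian over the $s$-line. Its fibre is $\Gr^r$ for $s\ne0$ and $\Gr$ for $s=0$. Let $\bar\cc$ be the family of chains in it with fibres $\prod_a\bar C(\ul^a)$ for $s\neq0$ and $\bar C(\ul)$ for $s=0$. Let $\cy\subset\bar\cc$ be the closure of $\bc^*\times Z_1\times\cdots\times Z_r$.

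\begin{proposition}\label{prFusion}
For a top component $Z$ of $P(\ul)$, the coefficient of $b_Z$ in $b_{Z_1}\cdots b_{Z_r}$ is the multiplicity of $Z$ in the divisor of $s$ on $\cy$.
\end{proposition}

\begin{proof}
We use the standard properties of the fusion product \cite[Section 5]{MV}. The intersection complex $\mathcal F$ of $\bar\cc$ is locally acyclic over the $s$-line. On a fibre with $s\ne0$ it is the intersection complex. On the central fibre it is the twisted product, over $i$, of the convolutions $\IC_{\lam^1_i}*\cdots*\IC_{\lam^r_i}$. Its direct image under $y_n$ is, up to shift, the intermediate extension of its restriction to $s\ne0$. The cohomology of the fibres is constant, and the resulting identification $\bigotimes_a\bigotimes_iV(\lam^a_i)=\bigotimes_i\bigotimes_aV(\lam_i^a)$ is the permutation of the factors. There is no sign, as all degrees are even.

Over $s\neq0$, the vector $\bigotimes_ab_{Z_a}$ is a morphism to $(y_n)_*\mathcal F[2|\ul|]$ from the constant sheaf on the base section. Both are intermediate extensions with the same shift, so the morphism extends over $s=0$. We get a class $\xi\in H^{2|\ul|}(\bar\cc,\mathcal F)$ with support in the locus $y_n=o$. The product $b_{Z_1}\cdots b_{Z_r}$ is obtained by restricting $\xi$ to $s=0$ and applying the projections $\IC_{\lam_i^1}*\cdots*\IC_{\lam_i^r}\to\IC_{\lam_i}$.

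Let $\cc\subset\bar\cc$ be the open subset with fibres $\prod_aC(\ul^a)$ and $C(\ul)$. It is smooth over the line. On $\cc$ the complex $\mathcal F$ is constant, and the above projections are the identity. The polygons in $\cc$ have codimension at least $|\ul|$ in every fibre. So $\xi|_\cc$ is determined by its restriction to $s\ne0$, and it is the class of $\cy\cap\cc$. Its restriction to $C(\ul)$ is the class of the divisor of $s$. Now apply \eqref{eqSat}.
\end{proof}

The smooth group scheme $G(\bc[z]/q_s^M)$, $M\gg0$, preserves $\cy$ and acts transitively on the possible values of $y_1$ in each fibre of $\cc$. The multiplicities therefore do not change if we impose $y_1=\prod_a(z-sz_a)^{\lam_1^a}o$. From now on $\cy$ denotes this pinned family.

\section{Local rigidity}\label{seLocal}

\subsection{Free loops}

The variety $U$, the torus $\bt$ and the form $\Omega$ are defined over $\bq$. If $f$ is a point of $U$ with values in a $\bq$-algebra and $\partial$ is a derivation of that algebra, then $\partial f$ is a tangent vector at $f$. Derivations of $\bc$ act on power series coefficientwise.

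\begin{lemma}\label{leLog}
Let $k\supset\bq$ be a field with derivations $\partial_1,\dots,\partial_m$, and let $f\in U(k(\!(t)\!))$. Then $\Omega(\partial_1f,\dots,\partial_mf)\in k[[t]]$.
\end{lemma}

\begin{proof}
The point $f$ extends to a $k[[t]]$-point of a normal crossing compactification. Near it, $\Omega$ is a regular function times a product of forms $d\varphi$ and $d\varphi/\varphi$ with $\varphi$ regular. The $\partial_j$ do not lower the valuation of a series.
\end{proof}

\begin{dfn}
A loop $f$ is \emph{free} if $\Omega(\partial_1f,\dots,\partial_mf)\in\co^\times$ for some derivations $\partial_j$ of $\bc$.
\end{dfn}

The $\partial_jf$ are then independent, so $f$ lies in no proper subvariety defined over $\bq$. In particular $f\in\bt(\ck)$. For a loop in $\bt(\ck)$, the constant term of $\Omega(\partial_1f,\dots,\partial_mf)$ is the logarithmic Jacobian of the leading coefficients of its coordinates. Hence the free loops are the loops in $\bt(\ck)$ whose leading coefficients are algebraically independent over $\bq$. The valuations of the coordinates form the \emph{type} $l\in\Sk$ of $f$. For $\varphi\in\bq(U)$, the number $\val\varphi(f)$ is the value on $\varphi$ of the monomial valuation $l$.

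Let $\Xi\subset\Sk$ be the set of types of the free loops with all $u_i\in N(\co)$. Let $\ul(l)$ be the sequence of the valuations of the $h_i$.

\begin{fact}[{\cite[Theorem 2.20]{GS1}}]\label{faGS}
Let $l\in\Xi$. Then $\ul(l)$ is dominant, and the $G(\co)$-translates of the polygons of the free loops of type $l$ are dense in a top component $Z_l$ of $P(\ul(l))$. The map $l\mapsto Z_l$ is a bijection from $\Xi$ onto the set of all top components.
\end{fact}

Put $b_l=b_{Z_l}$. For $\kappa=(\kappa_i)\in\Lambda^n$, the action of $t^{-\kappa}\in T^n(\ck)$ translates all types by a fixed element of $\Sk$, which we also call $\kappa$. By \eqref{eqAct} we have $\lam_i(\kappa)=\kappa_{i-1}+\kappa_i^*$. Also by \eqref{eqAct}, dominant $\kappa$ lie in $\Xi$, and for any $l\in\Sk$ we have $l+\kappa\in\Xi$ once $\kappa$ is sufficiently dominant.

\subsection{Deformations of a free loop}

\begin{lemma}\label{leRigid}
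Let $S=\bc[[\eps,t]]$ and $f\in U(S[t^{-1}])$. Assume that $f$ is free modulo $\eps$. Then for every nonzero $\varphi\in\bq[U]$, the series $\varphi(f)$ is a power of $t$ times a unit of $S$.
\end{lemma}

\begin{proof}
Choose the $\partial_j$ as in the definition of freeness. Let $J=\Omega(\partial_1f,\dots,\partial_mf)$, and let $J_j$ be the same expression with $\partial_j$ replaced by $\partial_\eps$. By Lemma \ref{leLog} for $k=\bc(\!(\eps)\!)$, all these elements of $S[t^{-1}]$ lie in $S$. By freeness $J$ is a unit. So
$$
\partial=\partial_\eps-\sum_j(J_j/J)\,\partial_j
$$
is a derivation of $S$. It kills $t$, and $\partial f=0$ by Cramer's rule.

Write $\varphi(f)=t^e\psi$ with $\psi\in S$ not divisible by $t$. Then $\partial\psi=0$. So the nonzero series $\bar\psi=\psi(\eps,0)$ satisfies $\partial_\eps\bar\psi=\sum_j a_j\partial_j\bar\psi$ with $a_j\in\bc[[\eps]]$. The order in $\eps$ of the right hand side is at least that of $\bar\psi$. This forces $\bar\psi(0)\ne0$.
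\end{proof}

\begin{proposition}\label{prUnique}
Let $f\in\cl(\ul)$ be free of type $l$. Then $Z_l$ is the only top component of $P(\ul)$ containing the polygon of $f$.
\end{proposition}

\begin{proof}
Suppose that the polygon lies in $Z_{l'}$. Consider the pinned polygons in $Z_{l'}$ together with $A_0=N$, a point $A_1\in t^{\lam_1}T(\co)\bar w_0N$, and decorated flags $A_i$ integral at $y_i$ for $2\le i\le n-1$. These data form a bundle over $Z_{l'}$ with fibre $T(\co)\times(G/N)(\co)^{n-2}$. By Lemma \ref{leLift}, the loops of $\cl(\ul)$ over $Z_{l'}$ form an open subset of it.

Let $0\neq\varphi\in\bq[U]$. Each coefficient of the series $\varphi$ depends only on a finite truncation of the bundle, which is an irreducible variety. So $\val\varphi$ has a generic value, and through every loop over $Z_{l'}$ there is an arc along which this value is taken for $\eps\ne0$. By Lemma \ref{leRigid}, $\val\varphi$ takes its generic value at every free loop over $Z_{l'}$. Hence all these loops have the same type, and $l=l'$.
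\end{proof}

\section{From loops to rational curves}\label{seGlobal}

\subsection{Curves through a generic point}

Put $z_r=0$. Choose $z_1,\dots,z_{r-1}$ and a point $x\in\bt(\bc)$ such that these numbers and the coordinates of $x$ are algebraically independent over $\bq$. Choose derivations $\partial_1,\dots,\partial_m$ of $\bc$ which kill the $z_a$ and satisfy $\Omega(\partial_1x,\dots,\partial_mx)=1$. By a \emph{curve} we mean a morphism
$$
\gamma:\bp^1\setminus\{z_1,\dots,z_r\}\to U,\qquad\gamma(\infty)=x .
$$
Its \emph{germ} at $z_a$ is the loop obtained by expanding in $t=z-z_a$.

\begin{lemma}\label{leCurve}
Let $\gamma$ be a curve.
\begin{itemize}
\item[(a)] We have $\Omega(\partial_1\gamma,\dots,\partial_m\gamma)=1$. In particular all germs of $\gamma$ are free.
\item[(b)] Let $\xi$ be a section of $\gamma^*TU$ which vanishes at $\infty$. Assume that $\xi(\log p)$ is regular at all $z_a$ for every coordinate $p$ of $\bt$. Then $\xi=0$.
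\item[(c)] If $r=1$, then $\gamma$ is constant.
\end{itemize}
\end{lemma}

\begin{proof}
The function in (a) is regular at the $z_a$ by Lemma \ref{leLog}. So it is constant, and its value at $\infty$ is $1$. If we replace one of the $\partial_j\gamma$ by $\xi$, the function remains regular, because near $z_a$ it is a determinant of regular logarithmic derivatives. It vanishes at $\infty$, hence everywhere. This gives (b). For (c) take $\xi=z\,d\gamma/dz$.
\end{proof}

\begin{dfn}
For $r\ge2$ and $l_1,\dots,l_r\in\Sk$, let $\mathsf N(l_1,\dots,l_r)$ be the number of curves whose germ at $z_a$ has type $l_a$ for all $a$.
\end{dfn}

These are the numbers of \cite[Definition 1.1]{KY}, summed over all curve classes. Indeed, let $l=e\cdot\operatorname{ord}_E$ for a boundary divisor $E$ of a normal crossing compactification. A free germ of type $l$ meets the open stratum of $E$ with order $e$. Conversely, the only elements of $\Sk$ centered in this stratum are the multiples of $\operatorname{ord}_E$. Similarly, a free germ has type $0$ if and only if it lies in $U(\co)$.

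\begin{fact}[{\cite[Theorem 1.2 and Remark 1.3]{KY}}]\label{faKY}
The numbers $\mathsf N$ are finite. There is a commutative associative algebra $\cm$ with basis $(\theta_l)_{l\in\Sk}$ and unit $\theta_0$ such that $\operatorname{Tr}(\theta_{l_1}\cdots\theta_{l_r})=\mathsf N(l_1,\dots,l_r)$, where $\operatorname{Tr}$ is the coefficient of $\theta_0$.
\end{fact}

\begin{lemma}\label{leTrace}
The bilinear form $\operatorname{Tr}(\theta\theta')$ on $\cm$ is nondegenerate, and $\theta_l\theta_\kappa=\theta_{l+\kappa}$ for $l\in\Sk$ and $\kappa\in\Lambda^n$.
\end{lemma}

\begin{proof}
As $U$ is factorial, $U\setminus\bt$ has an equation $\chi\in\bc[U]$. It is a monomial on $\bt$, so it defines a linear form on $\Sk$. Let $\gamma$ be counted by $\mathsf N(l,-l')$. Then $\chi(l')-\chi(l)$ is the number of zeros of $\chi\circ\gamma$ on the punctured line. If there are none, then $\gamma$ lies in $\bt$, so $l=l'$ and $\gamma$ is unique. Given a nonzero element $\sum c_l\theta_l$, choose $l'$ with $c_{l'}\ne0$ and $\chi(l')$ minimal. The pairing of this element with $\theta_{-l'}$ is then $c_{l'}$.

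Acting by $\bigl((z-z_2)/(z-z_1)\bigr)^\kappa$ shows that $\mathsf N(l,\kappa,l')=\mathsf N(l+\kappa,0,l')$ for all $l'$. The second claim follows from the first.
\end{proof}

\subsection{A transversal slice}

\begin{theorem}\label{thCount}
Let $r\geq 2$, let $l_1,\dots,l_r\in\Xi$, and let all entries of $\kappa\in\Lambda^n$ be regular dominant. The coefficient of $b_\kappa$ in $b_{l_1}\cdots b_{l_r}$ is $\mathsf N(l_1,\dots,l_{r-1},l_r-\kappa)$.
\end{theorem}

Write $\ul^a=\ul(l_a)$. We may assume that
\begin{equation}\label{eqSum}
\sum_a\lam_i^a=\kappa_{i-1}+\kappa_i^*\qquad\text{for all }i.
\end{equation}
Otherwise the coefficient vanishes for degree reasons, and there is no curve, since the valuations of the map $h_i\circ\gamma$ to $T$ must add up to zero.

Let $\cy$ be the pinned family attached to $Z_{l_1},\dots,Z_{l_r}$. We translate it by $z^{-\kappa_0}$, so that
$$
y_0=z^{-\kappa_0}o,\qquad y_1=z^{-\kappa_0}\prod_a(z-sz_a)^{\lam_1^a}\,o .
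$$
Let $g_0=1,g_1,\dots,g_{n-1}$ be the frames of $x$. Let $\cy^\circ\subset\cy$ be the open subset where
$$
y_i=g_i\,z^{-\kappa_i}\phi_i(z)\,o\qquad(2\le i\le n-1)
$$
for morphisms $\phi_i:\bp^1\setminus\{sz_1,\dots,sz_r\}\to G$ with $\phi_i(\infty)=1$. The $\phi_i$ are unique and their poles have bounded order. So $s$ and finitely many Taylor coefficients at $\infty$ of the $\log\phi_i$ embed $\cy^\circ$ as a closed subvariety of $\ba^1\times E$, for a vector space $E$.

The loop rotation $z\mapsto z/\zeta$ preserves $\cy^\circ$. It acts by $s\mapsto\zeta s$ and $\phi_i(z)\mapsto\zeta^{\kappa_i}\phi_i(z/\zeta)\zeta^{-\kappa_i}$. For $\alpha$ a root or zero, the coefficients of $\log\phi_i$ in $z^{-j}\mathfrak g_\alpha$ have weight $j+\la\alpha,\kappa_i\ra$. Decompose $E=E_{\le0}\oplus E_{>0}$ accordingly, and let
$$
\pi:\cy^\circ\to\ba^1\times E_{\le0}
$$
be the projection. The dimension of $E_{\le0}$ is $\sum_{i=2}^{n-1}\la2\rho,\kappa_i\ra$. By \eqref{eqSum} this is the dimension of the fibres of $\cy$. The fibre $\pi^{-1}(s,0)$ is given by the conditions
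\begin{equation}\label{eqSlice}
z^{-\kappa_i}\phi_i(z)z^{\kappa_i}\to1\qquad(z\to\infty).
\end{equation}
We will compute the local degree of $\pi$ at the origin in two ways.

\begin{lemma}\label{leSlice}
The fibre $\pi^{-1}(1,0)$ is in bijection with the set of curves with germs of types $l_1,\dots,l_{r-1},l_r-\kappa$. The fibre $\pi^{-1}(0,0)$ contains no point other than the origin.
\end{lemma}

\begin{proof}
To a point of $\cy^\circ$ we attach the decorated flags
\begin{equation}\label{eqFlags}
A_0=z^{-\kappa_0}N,\qquad A_1=z^{-\kappa_0}\prod_a(z-sz_a)^{\lam_1^a}\,h_1(x)\bar w_0N,\qquad A_i=g_iz^{-\kappa_i}\phi_i(z)N .
\end{equation}
At every finite place $A_i$ is integral at $y_i$. If \eqref{eqSlice} holds, then $\gamma=(A_iz^{\kappa_i})$ is regular at $\infty$ with value $x$. So $D(A_{i-1},A_i)$ has at $\infty$ a zero of order exactly $\la2\rho,\kappa_{i-1}+\kappa_i^*\ra$. By Lemma \ref{leLift} and \eqref{eqSum}, this is the largest possible number of its poles. Hence it has no other zeros, and equality holds in Lemma \ref{leLift} at each $sz_a$.

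For $s=1$ it follows that $\gamma$ is a curve, and that the germ of $(A_i)$ at $z_a$ lies in $\cl(\ul^a)$ and gives the polygon we started from. This germ is free by Lemma \ref{leCurve}\,(a), so it has type $l_a$ by Proposition \ref{prUnique}. Thus $\gamma$ has the required types. For $s=0$ we get a curve with a single puncture. It is constant by Lemma \ref{leCurve}\,(c), so $y_i=g_iz^{-\kappa_i}o$ and all $\phi_i=1$.

Conversely, let $\gamma$ be a curve of the given types, with frames $F_i(z)$. Put $y_i=F_i(z)z^{-\kappa_i}o$. The map $h_1\circ\gamma$ is determined by its valuations and its value at $\infty$, so $y_0$ and $y_1$ are as prescribed. By Fact \ref{faGS} we get a point of $\cy$ over $s=1$.

At $\infty$, write $g_i^{-1}F_i=b\,u$ with $b\in B^-[[z^{-1}]]$ and $u\in N[[z^{-1}]]$, both with constant term $1$. The series $z^{\kappa_i}bz^{-\kappa_i}$ also tends to $1$. The series $z^{\kappa_i}uz^{-\kappa_i}$ lies in the subgroup of $N(\!(z^{-1})\!)$ in which the coordinate of each root $\alpha$ has degree less than $\la\alpha,\kappa_i\ra$ in $z$. In this subgroup it factors as $u'u''$ with $u'(\infty)=1$ and $u''\in N[z]$. Then
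$$
\phi_i=z^{\kappa_i}bz^{-\kappa_i}u'=z^{\kappa_i}g_i^{-1}F_iz^{-\kappa_i}(u'')^{-1}
$$
is regular away from the $z_a$, equals $1$ at $\infty$, represents $y_i$, and satisfies \eqref{eqSlice}. The flags \eqref{eqFlags} give back $\gamma$, so the two constructions are inverse to each other.
\end{proof}

\begin{lemma}\label{leOne}
The map $\pi$ has local degree $1$ at every point of $\pi^{-1}(1,0)$.
\end{lemma}

\begin{proof}
The fibre is finite by Lemma \ref{leSlice} and Fact \ref{faKY}. By equivariance we may restrict to $s=1$. Suppose that the local degree is at least $2$ at a point with curve $\gamma$. Then there are two different arcs $\phi(\eps)$ and $\phi'(\eps)$ in $\cy^\circ$ through this point with the same image in $E_{\le0}$. Let $\eps^e$ be the first order at which they differ.

By \eqref{eqFlags} the arcs define two formal deformations of $\gamma$ over $\ba^1\setminus\{z_1,\dots,z_r\}$. These agree modulo $\eps^e$, so their difference at order $e$ is a section $\xi$ of $\gamma^*TU$. The series $\log\phi_i(0)$ and $\log\phi_i'-\log\phi_i$ involve only positive weights, and such series form a Lie algebra. It follows that $\xi$ is regular at $\infty$ and vanishes there.

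At $z_a$, equality holds in Lemma \ref{leLift} for $\eps=0$. So the series $D(A_{i-1},A_i)$ are units of $S[t^{-1}]$, and both deformations define points of $U(S[t^{-1}])$. By Lemma \ref{leRigid}, every coordinate $p$ of $\bt$ is along both of them the same power of $t$ times a unit. Hence $\xi(\log p)$ is regular at $z_a$. Lemma \ref{leCurve}\,(b) gives $\xi=0$.

The two deformations therefore have the same frames modulo $\eps^{e+1}$. By Lemma \ref{leLift} over $\bc(\!(\eps)\!)$, the frames give the polygons of the two arcs. So the arcs agree modulo $\eps^{e+1}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thCount}]
The origin of $\ba^1\times E$ is the polygon of the free loop $x\cdot z^{-\kappa}$, whose type is $\kappa$. By Proposition \ref{prUnique}, $Z_\kappa$ is the only top component through it. The points of $E_{\le0}$ are the polygons $y_i=g_in_i(z)z^{-\kappa_i}o$ with $n_i=z^{-\kappa_i}\phi_iz^{\kappa_i}\in N^-[z]$. Near the origin the consecutive flags $g_in_i(0)B$ remain opposite, so these polygons have sides $\ul(\kappa)$. For dimension reasons, $Z_\kappa$ coincides with $E_{\le0}$ near the origin.

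The rotation by $\zeta=s$ maps $\pi^{-1}(1,0)$ onto $\pi^{-1}(s,0)$, and these finitely many points tend to the origin as $s\to0$. If the origin does not lie in $\cy^\circ$, then this fibre is empty, $Z_\kappa\not\subset\cy$, and both numbers in the theorem are zero.

Otherwise the origin is isolated in its fibre by Lemma \ref{leSlice}. So $\pi$ is near the origin a finite branched covering, say of degree $\delta$. Counting the points over $(s,0)$ for small $s\neq 0$, Lemmas \ref{leSlice} and \ref{leOne} give $\delta=\mathsf N(l_1,\dots,l_r-\kappa)$. On the other hand, the direct image of the divisor of $s$ is $\delta\cdot[E_{\le0}]$. Near the origin this divisor is a multiple of $Z_\kappa$, on which $\pi$ is an isomorphism. So $\delta$ is the multiplicity of $Z_\kappa$, and Proposition \ref{prFusion} completes the proof.
\end{proof}

\begin{corollary}\label{coMirror}
The linear map $b_l\mapsto\theta_l$ extends to an isomorphism of algebras $R^\times\simeq\cm$.
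\end{corollary}

\begin{proof}
Write $b_{l_1}b_{l_2}=\sum c_{l'}b_{l'}$. Given $l\in\Sk$, choose $\kappa$ regular dominant with $l+\kappa\in\Xi$. We compute the coefficient of $b_\kappa$ in $b_{l_1}b_{l_2}b_{l+\kappa}$ by Theorem \ref{thCount}, once with $r=3$ and once with $r=2$. This gives $\mathsf N(l_1,l_2,l)=\sum c_{l'}\mathsf N(l',l)$. By Lemma \ref{leTrace}, $\theta_{l_1}\theta_{l_2}=\sum c_{l'}\theta_{l'}$. So $R$ embeds into $\cm$.

If $\kappa$ has a single nonzero entry and this entry is fundamental, then $b_\kappa$ has the degree of one of the pairings in Fact \ref{faA}, and so is a multiple of it. By Lemma \ref{leTrace} the $\theta_\kappa$ are invertible and multiplicative in $\kappa$, and $\theta_l=\theta_{l+\kappa}\theta_\kappa^{-1}$.
\end{proof}

For any $l\in\Sk$ we can now put $b_l=b_{l+\kappa}/b_\kappa$ with $\kappa$ sufficiently dominant. These vectors form the \emph{Satake basis of $R^\times$}.

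\section{Theta functions}\label{seTheta}

\subsection{The initial cluster}

\begin{lemma}\label{leInit}
For every mutable $j$ there is $e_j\in\Xi$ with $\ul(e_j)=\ul^{(j)}$ such that the valuation $e_j$ takes the value $\delta_{jk}$ on $Y_k$.
\end{lemma}

\begin{proof}
We use the notation $i,w,\omega,\lam_\pm$ of \eqref{eqDeg}. Take a free loop \eqref{eqTorus} with $\val p_k=1$ if $k>j$ and $c_k=c_j$, and $\val p_k=0$ otherwise. Let $\val\tau_{i'}$ be $0$, $\lam_+$ or $\omega$ according as $i'<i$, $i'=i$ or $i'>i$. Its type $e_j$ has the required values on the $Y_k$.

The flag $A_{i'}$ is integral at $y_{i'}=x^{(i')}\tau_{i'}o$, and $A_0$ is integral at $y_0=o$. By Lemma \ref{leLift} it suffices to show that the distances $d(y_{i'-1},y_{i'})$ and the valuations of the $h_{i'}$ are both given by \eqref{eqDeg}. We may take all coordinates to be monomials in $t$.

Let $x'\in N$ be the product of the factors up to position $j$. For $i'>i$ we have $x^{(i')}=x't^\omega x''t^{-\omega}$ with $x''\in N$. So $y_{i'}=o$ for $i'<i$, and $y_{i'}=x't^\omega o$ for $i'>i$, while $y_i=x^{(i)}t^{\lam_+}o$. This settles all sides except the one from $y_i$ to $y_{i+1}$.

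For this side, translate by the inverse of $x^{(i)}$. The part of the $i$-th block up to $j$ lies in $B^-wB^-$. Hence $y_{i+1}\in N^-t^{w\omega}o$, and $N^-$ fixes $y_i=t^{\lam_+}o$. The distance is therefore the dominant conjugate $\lam_-^*$ of $w\omega-\lam_+$. Up to signs, the product over the whole block lies in $N^-\prod_k\beta_k^\vee(p_k)\,\bar w_0N^-$, where the $\beta_k^\vee$ are the positive coroots in the order given by the block. The valuation of its torus part is $w\omega-w_0\omega$. So $A_{i+1}\in N^-(\ck)T(\co)t^{w\omega}N$, whereas $A_i\in T(\co)t^{\lam_+}\bar w_0N$. This gives $\val h_{i+1}=w_0(w\omega-\lam_+)=\lam_-^*$.
\end{proof}

The cocharacters killed by all $Y_j$ are exactly the $\kappa\in\Lambda^n$. So the $e_j$ and the fundamental $\kappa$ form a basis of $\Sk$. The corresponding Satake vectors are multiples of the initial cluster variables of Fact \ref{faA}.

\subsection{Comparison of the bases}

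The seed of Fact \ref{faX} has a Langlands dual seed $\Sigma$, whose torus has character lattice $\Sk$. It has full rank because $U$ is factorial, and it has a reddening sequence. So its theta functions $\vartheta_l$, $l\in\Sk$, form a basis of its upper cluster algebra \cite{GHKK}. Each $\vartheta_l$ is the monomial $l$ times a polynomial in the monomials $\hat y_j$, where $1+\hat y_j$ is the $j$-th exchange polynomial up to a monomial factor.

\begin{fact}[{\cite[Theorem 1.19]{KY}, \cite[Theorem 1.1]{Ma}}]\label{faComp}
The map $\theta_l\mapsto\vartheta_l$ is an isomorphism from $\cm$ onto the upper cluster algebra of $\Sigma$.
\end{fact}

The first reference covers the simply laced case. The second allows skew-symmetrizable seeds. It counts curves in the interior of a blown-up toric variety, assumed to contain no complete curve. This interior maps to $U$ by an isomorphism in codimension one. As $U$ is smooth, it is an open subset of $U$, with complement of codimension at least two. Our curves avoid this complement: for fixed $z$, the combinations of the $\partial_j$ which kill $z$ show, by Lemma \ref{leCurve}\,(a), that $\gamma(z)$ has transcendence degree at least $m-1$. So the counts agree, and Lemma \ref{leTrace} gives the statement.

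Inverting all coordinates of $\bt$ and changing the sign of the exchange matrix does not change the cluster Poisson variety. We choose the sign for which $\vartheta_l$ is the monomial $l$ whenever the valuation $l$ is nonnegative on all $Y_j$.

\begin{lemma}\label{leSign}
The set of theta functions of $\Sigma$ is unchanged if one inverts the $\hat y_j$ on some connected components of its mutable part.
\end{lemma}

\begin{proof}
The scattering diagrams of different components commute, so it suffices to invert all $\hat y_j$. The new diagram is the image of the old one under $l\mapsto-l$. So the new theta functions are obtained by expanding the old ones in the negative chamber and applying $l\mapsto-l$. The negative chamber is the chamber of the seed at the end of a reddening sequence, and $l\mapsto-l$ identifies this seed with $\Sigma$, up to a permutation of the indices and frozen factors. The claim follows from the invariance of theta functions under mutation \cite[Proposition 3.6]{GHKK}.
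\end{proof}

\begin{theorem}\label{thTheta}
For every $G$ and every $n\ge3$, the Satake basis of $R^\times$ is its theta basis, once the initial cluster variables are rescaled to be Satake vectors. This rescaling preserves the exchange relations and multiplies each theta function by a scalar.
\end{theorem}

\begin{proof}
By Corollary \ref{coMirror} and Fact \ref{faComp}, $R^\times$ is the upper cluster algebra of $\Sigma$, and $b_l=\vartheta_l$. As cluster of $\Sigma$ we may take the $b_{e_j}$ and the fundamental $b_\kappa$. By Lemma \ref{leInit} this is, up to scalars, the cluster of the seed $\Sigma'$ of Fact \ref{faA}. It remains to compare the exchange polynomials $P_j$ and $P_j'$ of the two seeds.

The element $P_j'/b_{e_j}$ lies in $R^\times$. So it is a Laurent polynomial in the cluster obtained from $\Sigma$ by mutation at $j$. This means that $P_j$ divides $P_j'$ in the ring of Laurent polynomials in the other variables. By symmetry $P_j'$ divides $P_j$. Hence $\hat y_j'=\hat y_j^{\pm1}$ as rational functions. Both exchange matrices are skew-symmetrizable, so the sign is constant on each connected component. Now apply Lemma \ref{leSign}.
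\end{proof}

The general properties of theta functions \cite{GHKK} now apply to the Satake basis.

\begin{corollary}
The Satake basis of $R^\times$ contains all cluster monomials and is permuted by every cluster automorphism. In every cluster, each of its vectors is a Laurent polynomial with nonnegative integer coefficients, given by a count of broken lines. The multiplicities in Proposition \ref{prFusion} are also given by counts of broken lines.
\end{corollary}

\begin{exam}
Let $n=4$. For $G^\vee=SL_2$ the algebra $R$ is generated by the brackets $[ij]$. The relation $[13][24]=[12][34]+[14][23]$ says that the fusion of the two diagonals has two components, each of multiplicity one.

For any $G$, invert the pairings between the factors $1,2$ and between the factors $3,4$, and set them equal to $1$. The result is $\bc[G^\vee]$. These pairings permute the localized Satake basis freely. So the top components of the varieties of quadrilaterals give a basis of $\bc[G^\vee]$ with nonnegative structure constants.
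\end{exam}

\section{The symmetry of the MV bases of tensor products}\label{seSym}

\subsection{From polygons to MV cycles}

Let now $n\ge1$, and let $T_\mu=N^-(\ck)t^\mu o$. The weight space $V(\ul)_\mu$ consists of the classes of degree $2|\ul|+\la2\rho,\mu\ra$ supported where $y_n\in\overline{T}_\mu$. Its \emph{MV basis} is given by the fundamental classes of the components of $\{y\in C(\ul)\mid y_n\in T_\mu\}$ \cite{BGL}. We use two of its properties.
\begin{itemize}
\item[(i)] For $n=1$, the highest divided power of a Chevalley generator $E_c$ of $\mathfrak g^\vee$ which does not kill a given basis vector maps it to a basis vector \cite{BKK}.
\item[(ii)] The transition matrix between the MV basis of $V(\ul)$ and the tensor product of the MV bases of the $V(\lam_i)$ is unitriangular for a suitable order \cite[Section 5]{BGL}.
\end{itemize}

For dominant $\nu,\nu'$ with $\mu=\nu^*-\nu'$, let
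$$
\mathrm{ct}:\bigl(V(\nu)\otimes V(\ul)\otimes V(\nu')\bigr)^{G^\vee}\to V(\ul)_\mu
$$
take the coefficient of the lowest weight vector of $V(\nu)$ and of the highest weight vector of $V(\nu')$.

\begin{lemma}\label{leContract}
If $\nu$ and $\nu'$ are sufficiently dominant, then $\mathrm{ct}$ maps the Satake basis onto the MV basis.
\end{lemma}

\begin{proof}
The lowest weight space is $H^0$ and the highest weight space is the top cohomology. So $\mathrm{ct}$ is the restriction to the chains with $y_1=t^{-\nu^*}o$, followed by integration over the last vertex. Both operations are defined in the Beilinson--Drinfeld family, and over distinct points this description is the K\"unneth formula.

Translate by $t^{\nu^*}$. Forgetting the last vertex identifies the polygons with the given $y_1$ with the chains in $\bar C(\ul)$ whose endpoint $y$ satisfies $d(y,t^{\nu^*}o)\le\nu'$. These endpoints lie in $\overline T_\mu$. On a bounded part of $\Gr$, and for $\nu$ sufficiently dominant, the condition $d(y,t^{\nu^*}o)=\nu'$ is equivalent to $y\in T_\mu$. So the top components correspond to the MV cycles, and $\mathrm{ct}$ maps fundamental classes to fundamental classes.
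\end{proof}

\subsection{Reversal}

Let $\iota:V(\lam)\to V(\lam^*)$ be the linear isomorphism which exchanges the actions of the Chevalley generators $E_c$ and $F_c$ and maps the highest MV vector to the lowest one. Let $\sigma$ be the corresponding bijection of crystals. Put $\ul^*=(\lam_n^*,\dots,\lam_1^*)$ and
$$
\iota(v_1\otimes\cdots\otimes v_n)=\iota v_n\otimes\cdots\otimes\iota v_1,\qquad\sigma(Z_1,\dots,Z_n)=(\sigma Z_n,\dots,\sigma Z_1).
$$

\begin{theorem}\label{thSym}
The map $\iota$ sends the MV basis of $V(\ul)$ onto the MV basis of $V(\ul^*)$. The entries of the transition matrices in {\rm(ii)} satisfy $a_{\mathbf Z,\mathbf Z'}=a_{\sigma\mathbf Z,\sigma\mathbf Z'}$.
\end{theorem}

\begin{proof}
\emph{Invariants.} Assume first $n\ge3$. The automorphism $(A_i)\mapsto(A_{-i})$ of $U$ preserves $\Omega$ up to a scalar, since the logarithmic volume form is unique. So it preserves free loops and the numbers $\mathsf N$. It maps $\cl(\ul)$ to $\cl(\ul^*)$. By Lemma \ref{leTrace} and Corollary \ref{coMirror} it induces an automorphism $\varrho$ of $R$ which permutes the Satake basis and maps degree $\ul$ to degree $\ul^*$.

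After rescaling in each degree, $\iota$ is an automorphism of $R$ as well. Then $\iota^{-1}\varrho$ preserves degrees, so it multiplies each initial cluster variable by a scalar. The image of $P_j$ is again divisible by $b_{e_j}$. As in the proof of Theorem \ref{thTheta}, it is therefore a multiple of $P_j$. So $\iota^{-1}\varrho$ fixes all $\hat y_j$, and every theta function is an eigenvector. Thus $\iota$ permutes the Satake basis up to scalars.

\emph{Tensor products, up to scalars.} Let $n\ge1$ and apply the above to polygons with $n+2$ sides. The maps $\iota$ and $\mathrm{ct}$ commute up to a scalar. By Lemma \ref{leContract}, $\iota$ maps each MV vector of $V(\ul)$ to a multiple of an MV vector of $V(\ul^*)$.

\emph{The scalars for $n=1$.} Let $b$ be an MV vector. Let $e$ and $f$ be maximal with $E_c^{(e)}b\ne0$ and $F_c^{(f)}b\ne0$. By (i) and the previous step, $F_c^{(f)}b$ is a multiple of an MV vector. The representation theory of $\mathfrak{sl}_2$ gives $E_c^{(e+f)}F_c^{(f)}b=E_c^{(e)}b$, where the power $e+f$ is again maximal. By (i), $F_c^{(f)}b$ is therefore itself an MV vector.

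Now a sequence of maximal divided powers of the $E_c$ takes $b$ to the highest MV vector. The corresponding sequence for the $F_c$ takes $\iota b$ to the lowest MV vector. So $\iota b$ is an MV vector, and $\iota$ induces $\sigma$.

\emph{The scalars in general.} By the case $n=1$, $\iota$ matches the two tensor product bases through $\sigma$. So the two unitriangular transition matrices differ, after this relabelling, by a permutation and a rescaling of the MV vectors. In a unitriangular matrix the identity is the only permutation which picks out nonzero entries only. Hence the permutation is trivial, and the diagonal entries show that all scalars are $1$.
\end{proof}

\end{document}
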